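\documentclass{article}
\usepackage[letterpaper,margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}

\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{proposition}
\declaretheorem[sibling=theorem]{corollary}
\declaretheorem[sibling=theorem]{fact}
\declaretheorem[sibling=theorem]{question}
\declaretheorem[sibling=theorem,style=definition]{definition}
\declaretheorem[sibling=theorem,style=remark]{remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\SOS}{\mathrm{SOS}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\Tr}{\mathrm{Tr}}

\title{Is the Square-Root Barrier Universal for Sum-of-Squares?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
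We study two certification problems for an $N$-vertex graph: showing that it has neither a large clique nor a large independent set, and showing that any two large vertex sets span about half of the possible edges between them. The second property is that of a two-source extractor. Eigenvalue certificates for both problems stop at sets of size $\sqrt N$, and on a random graph so does every constant degree of the sum-of-squares (SoS) hierarchy, up to a factor $N^{o(1)}$. We show that this barrier is not universal.

We construct a regular graph with asymptotically the same density, second eigenvalue and Lov\'asz number as a Paley graph. Degree-8 SoS certifies that it is a two-source extractor for sets of size $O(N^{7/15})$, and degree $O(1/\epsilon)$ does so for sets of size $N^{1/3+\epsilon}$, with polynomially small error. The SoS bounds on its clique and independence numbers obey the same exponents. The graph has a clique of size $(1+o(1))N^{1/3}$, so the hierarchy reaches the true exponent.

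To our knowledge, these are the first constant-degree SoS certificates of two-source extraction below entropy rate $1/2$ for any function. The proof is elementary. It rests on a minus sign in the Fourier transform of an elliptic cone, which we turn into an SoS proof that subsets of the cone grow under addition.
\end{abstract}

\section{Introduction}

A random graph on $N$ vertices has no clique or independent set of size $3\log_2 N$, with high probability. The bounds that we can \emph{certify} in polynomial time are far weaker. Eigenvalues give $O(\sqrt N)$, and Barak et al.~\cite{BHK19} showed that every constant degree of the sum-of-squares (SoS) hierarchy gives at least $N^{1/2-o(1)}$ for the clique number. At the bottom of the hierarchy the obstruction has nothing to do with randomness. The degree-2 bound is the Lov\'asz number, and $\vartheta(G)\vartheta(\overline G)\ge N$ for \emph{every} graph~\cite{Lov79}.

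Whether higher degrees can do better on a structured graph has been studied mainly for the Paley graph on $\FF_p$, where any bound $p^{1/2-\epsilon}$ would settle an old problem in number theory. Kunisky and Yu~\cite{KY23} proved that the degree-4 value is $\Omega(p^{1/3})$ and gave numerical evidence that it is polynomially smaller than $\sqrt p$. That possibility is recorded as a conjecture in~\cite[Entry 12]{BDL26}. Behind it lies a more basic question, which to our knowledge was open:
\begin{quote}
\emph{Is there any dense pseudorandom graph whose Ramsey properties constant-degree SoS can certify polynomially below $\sqrt N$?}
\end{quote}
We answer this question in the affirmative. The general formulation is ours, and our results say nothing about the Paley graph itself.

\paragraph{Two certification problems: Ramsey graphs and extractors.}
In the first problem we must bound the clique number and the independence number of the same graph. Asking for both matters. A bound on just one of them is easy to certify for a suitable graph (Appendix~\ref{app:onesided}), whereas the Paley graph is self-complementary.

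The second problem is harder. Given an $N\times N$ matrix with entries $\pm1$, we must certify that every $k\times k$ submatrix has average entry close to $0$. Such a matrix is a \emph{two-source extractor} for entropy rate $\log k/\log N$. Chor and Goldreich~\cite{CG88} reached every rate above $1/2$ by an eigenvalue argument. Explicit constructions below $1/2$ began with Bourgain~\cite{Bou05}, and much lower rates are now known~\cite{Li26,LEE26}. We know of no constant-degree SoS proof for any of them.

There is a reason to doubt that such a proof exists. For every sign matrix $M$, the $N^2\times N^2$ matrix $M\otimes M$ contains an $N\times N$ all-ones submatrix, on the rows and columns indexed by pairs $(u,u)$. So no argument that is stable under tensor products can pass the square root. This rules out the familiar certificates that combine the Cauchy--Schwarz inequality with an operator norm bound.

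\paragraph{Proof strategy: a minus sign.}
Our vertices are the nonzero points of an elliptic cone $V_0\subseteq\FF_q^4$, so that $N\approx q^3$. Edges are determined by a bilinear form. The cone is almost its own Fourier transform, but with a negative coefficient. As a result, every function $g$ on $\FF_q^4$ satisfies
\begin{equation}\label{eq:intro}
\sum_{w\in V_0}\widehat g(w)+q^2\sum_{w\in V_0}g(w)=q^3g(0)+q\sum_{w}g(w).
\end{equation}
If both $g$ and $\widehat g$ are nonnegative, then each term on the left is at most the right side. We use this twice:
\begin{itemize}
\item[(I)] The bound on the second term shows that any set of $k\gg q$ vertices has few additive relations, so its iterated sums spread out.
\item[(II)] The bound on the first term shows that if the iterated sums of a set spread out, then few vertices are biased towards that set.
\end{itemize}
Both steps discard a large term because of its sign, and a tensor square destroys the sign. Every nonnegativity that we use is witnessed by a sum of squares of low degree.

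The outline of encoding each source on a quadric and then exploiting sumset growth is due to Bourgain~\cite{Bou05}; Lewko~\cite{Lew19} developed it using restriction theory. The Fourier transform of the cone is classical. The idea of dropping its negative part comes from finite field restriction estimates of Iosevich, Koh, Lee, Pham and Shen~\cite{IKL18} and of Koh, Lee and Pham~\cite{KLP20}. The bound in (II) is essentially their $L^2$ estimate. Our contribution is the recursion in (I) and the conversion of the whole argument into an SoS proof.

\paragraph{Summary of results.}
We define a regular graph $G_q$ on $N$ vertices, with sign matrix $H_q$. Its density is $1/2-o(1)$ and its nontrivial eigenvalues are at most $(1/2+o(1))\sqrt N$ in absolute value, which is asymptotically optimal. For two-source extraction we show the following.
\begin{itemize}
\item Degree 2 certifies nothing about $H_q$ on sets of size $(1-o(1))\sqrt N$.
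\item Degree 8 certifies any fixed error on sets of size $O(N^{7/15})$.
\item Degree $O(1/\epsilon)$ certifies error $N^{-\Omega(\epsilon^2)}$ on sets of size $N^{1/3+\epsilon}$.
\end{itemize}
For cliques and independent sets we show the following.
\begin{itemize}
\item The degree-2 bound is $(1+o(1))\sqrt N$ for both $G_q$ and its complement.
\item The degree-12 bound is $O(N^{7/15})$ for both, and the degree-$O(1/\epsilon)$ bound is at most $N^{1/3+\epsilon}$.
\item The clique number of $G_q$ is exactly $q-1=(1+o(1))N^{1/3}$. Hence the exponent $1/3$ cannot be lowered for this graph, in either problem.
\end{itemize}

\section{Results}

We begin with the relaxations. Throughout, $\Omega$ denotes a subset of a Boolean cube.

\begin{definition}[Pseudo-expectation]
A \emph{degree-$2d$ pseudo-expectation on $\Omega\subseteq\{0,1\}^n$} is a linear functional $\pE$ on real polynomials of degree at most $2d$ with three properties: $\pE[1]=1$; $\pE[p]=0$ whenever $p$ vanishes on $\Omega$; and $\pE[p^2]\ge0$ whenever $\deg p\le d$. It \emph{satisfies the constraint} $f=0$ if $\pE[fp]=0$ whenever $\deg(fp)\le 2d$.
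\end{definition}

\begin{definition}[Certified discrepancy]
Let $M\in\{\pm1\}^{N\times N}$, and let $1\le k,\ell\le N$ be integers. Define
\[
\disc_{2d}(M;k,\ell)=\sup_{\pE}\frac{|\pE[x^\top My]|}{k\ell}.
\]
The supremum is over degree-$2d$ pseudo-expectations on $\{0,1\}^N\times\{0,1\}^N$ that satisfy $\sum_u x_u=k$ and $\sum_v y_v=\ell$.
\end{definition}

Evaluation at a pair of sets is a pseudo-expectation. Therefore $\disc_{2d}$ bounds the absolute value of the average entry of every $k\times\ell$ submatrix, and by averaging, of every larger submatrix.

\begin{definition}[Certified clique number]
For a graph $G$, let $\SOS_{2d}(G)$ be the supremum of $\pE[\sum_v x_v]$ over degree-$2d$ pseudo-expectations on the set of indicator vectors of cliques of $G$.
\end{definition}

This is the relaxation studied in~\cite{KY23}. Indeed, a polynomial that vanishes on all cliques is reduced to zero by replacing $x_v^2$ with $x_v$ and deleting monomials that contain a non-edge, and neither step raises the degree. In particular $\SOS_2(G)=\vartheta(\overline G)$. Both relaxations are semidefinite programs of size $N^{O(d)}$. They receive only the matrix, with no algebraic labels on its rows or columns.

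\subsection{The graph}

Let $q$ be a power of $2$; asymptotic notation refers to $q\to\infty$. For $t\in\FF_q$, put $\psi(t)=(-1)^{\Tr(t)}$, where $\Tr:\FF_q\to\FF_2$ is the trace. For $z\in\FF_{q^2}$, put $\bar z=z^q$. On the four-dimensional $\FF_q$-space $W=\FF_q\times\FF_{q^2}\times\FF_q$, consider the quadratic form
\[
Q(a,z,b)=ab+z\bar z.
\]
Its polar form $B(u,v)=Q(u+v)+Q(u)+Q(v)$ is
\[
B\big((a,z,b),(a',z',b')\big)=ab'+a'b+z\bar z'+\bar zz'.
\]
This form is $\FF_q$-bilinear, symmetric and nondegenerate, and $B(u,u)=0$.

\begin{definition}[The cone graph]\label{def:graph}
Let $V_0=\{w\in W:Q(w)=0\}$, let $V=V_0\setminus\{0\}$, and let $N=|V|$. Write $h(u,v)=\psi(B(u,v))$, and let $H_q$ be the matrix $(h(u,v))_{u,v\in V}$. The graph $G_q$ has vertex set $V$, and distinct vertices $u,v$ are adjacent when $h(u,v)=1$.
\end{definition}

\begin{restatable}[Parameters]{proposition}{propparams}\label{prop:params}
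We have $N=q^3-q^2+q-1$. Each of the graphs $G_q$ and $\overline{G_q}$ is regular of degree $(1/2+o(1))N$, has all nontrivial eigenvalues at most $q^{3/2}/2+1$ in absolute value, and has $\SOS_2$ value $(1+o(1))\sqrt N$. The clique number of $G_q$ is $q-1$.
\end{restatable}

Both of our upper bounds involve the thresholds
\begin{equation}\label{eq:kappa}
\kappa_j=6\,q^{(j+5)/(j+3)},\qquad j=1,2,3,\ldots.
\end{equation}
Since $q^3\le2N$, we have $\kappa_j\le 9N^{1/3+2/(3j+9)}$. The first three exponents are $1/2$, $7/15$ and $4/9$.

\subsection{Discrepancy}

Our main theorem gives a certificate at each threshold.

\begin{restatable}[Upper bound]{theorem}{thmdisc}\label{thm:disc}
Let $j\ge1$, and let $k,\ell$ be integers with $\kappa_j\le k\le N$ and $1\le\ell\le N$. Then
\[
\disc_{4j}(H_q;k,\ell)\le\left(\frac{\kappa_j}{\ell}\right)^{1/(2j)}.
\]
\end{restatable}

In the other direction, degree 2 is stuck at the square root, and no degree goes below the cube root.

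\begin{restatable}[Lower bound]{proposition}{proplower}\label{prop:lower}
There is a threshold $k_0=(1-o(1))\sqrt N$ such that $\disc_2(H_q;k,k)\ge1$ for all integers $1\le k\le k_0$. For every $d$, we have $\disc_{2d}(H_q;k,k)\ge1$ for all integers $1\le k\le q-1$.
\end{restatable}

\paragraph{Comparison with explicit extractors.}
If one forgets the certificate, Theorem~\ref{thm:disc} gives a two-source extractor for every rate above $1/3$, with error exponentially small in the input length $\log_2N$. This passes the rates near $1/2$ and $4/9$ obtained from incidence theorems by Bourgain~\cite{Bou05} and Lewko~\cite{Lew19}. It is not a record: Li~\cite{Li26} handles every constant rate, and~\cite{LEE26} handles polynomially small rates with negligible error. What is new is the constant-degree proof, for which the best rate we know of in earlier work is $1/2$.

A related square-root bottleneck arises for restricted isometries. There K\"ummerle and Mixon~\cite{KM26} recently reached the exponent $2/3$, using strongly regular graphs in which small sets span few edges.

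\subsection{Cliques and independent sets}

If the size of the set is imposed as a constraint, we can take $y=x$ in Theorem~\ref{thm:disc}. A clique of size $k$ has $x^\top H_qx=k^2$, and an independent set has $x^\top H_qx=2k-k^2$. So degree 8 refutes both for every $k\ge2\kappa_2$. The relaxation $\SOS_{2d}$ has no size constraint, and for it we pay a slightly higher degree.

\begin{restatable}[Upper bound]{theorem}{thmclique}\label{thm:clique}
If $1\le j\le q/4$, then $\SOS_{6j}(G_q)\le2\kappa_j$ and $\SOS_{6j}(\overline{G_q})\le2\kappa_j$.
\end{restatable}

Letting $j$ grow gives the statement in the abstract.

\begin{corollary}
Fix $0<\epsilon<2/3$, and let $j=\lceil2/\epsilon\rceil$. For all sufficiently large $q$ and all integers $k$ with $N^{1/3+\epsilon}\le k\le N$,
\[
\disc_{4j}(H_q;k,k)\le N^{-\epsilon^2/12},\qquad
\max\big\{\SOS_{6j}(G_q),\SOS_{6j}(\overline{G_q})\big\}\le N^{1/3+\epsilon}.
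\]
\end{corollary}

\begin{proof}
For large $q$ we have $2\kappa_j\le 18N^{1/3+\epsilon/3}\le N^{1/3+\epsilon/2}$. Also $j\le3/\epsilon$. Now apply Theorems~\ref{thm:disc} and~\ref{thm:clique}.
\end{proof}

\begin{remark}
In particular, an SoS lower bound of $N^{1/2-o(1)}$ at all constant degrees cannot follow from regularity and optimal spectral expansion. This holds even for the weaker conclusion that the bound applies to at least one of $G$ and $\overline G$.
\end{remark}

\begin{remark}
The choice of quadratic form is essential. Replace $z\bar z$ by the split form $z_1z_2$ on $\FF_q^2$. Then the second plus sign on the left of~\eqref{eq:intro}, between the two sums, becomes a minus sign. The resulting graph still has about $q^3$ vertices, but the plane $b=z_2=0$ gives a clique of size $q^2-1$.
\end{remark}

The exponent $1/3$ is optimal for $H_q$. We do not know whether another matrix can do better.

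\begin{question}
Is there, for some $\delta<1/3$, a family of $N\times N$ sign matrices for which constant-degree SoS certifies discrepancy $o(1)$ on sets of size $N^{\delta}$?
\end{question}

\section{The Cone and Its Graph}

For $g:W\to\RR$, write $\widehat g(\xi)=\sum_{w\in W}g(w)h(w,\xi)$. The functions $h(\cdot,\xi)$ are exactly the characters of the additive group $W$, which has order $q^4$ and exponent $2$. Hence
\begin{equation}\label{eq:fourier}
g(0)=q^{-4}\sum_{\xi}\widehat g(\xi),\qquad
\widehat{f*g}=\widehat f\,\widehat g,\qquad
\widehat{fg}(\xi)=q^{-4}\sum_{\eta}\widehat f(\eta)\,\widehat g(\xi+\eta),
\end{equation}
where $(f*g)(w)=\sum_u f(u)g(w+u)$. Sums with no stated range run over $W$.

\subsection{The Fourier transform of the cone}

The next computation is standard; compare~\cite{KLP20} in odd characteristic.

\begin{lemma}\label{lem:cone}
We have $\widehat{\One_{V_0}}=q^3\One_{\{0\}}-q^2\One_{V_0}+q$. Consequently, every $g:W\to\RR$ satisfies
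\begin{equation}\label{eq:key}
\sum_{w\in V_0}\widehat g(w)+q^2\sum_{w\in V_0}g(w)=q^3g(0)+q\sum_{w}g(w).
\end{equation}
\end{lemma}

\begin{proof}
Fix $s\in\FF_q^\times$. We have $\sum_{a,b\in\FF_q}\psi(sab)=q$. The norm $z\mapsto z\bar z$ maps $\FF_{q^2}^\times$ onto $\FF_q^\times$ with fibers of size $q+1$, so $\sum_{z\in\FF_{q^2}}\psi(sz\bar z)=1-(q+1)=-q$. Multiplying the two sums gives $\sum_w\psi(sQ(w))=-q^2$.

In characteristic $2$ we have $sQ(w)+B(w,\xi)=sQ(w+\xi/s)+Q(\xi)/s$. Expanding $\One_{V_0}(w)=q^{-1}\sum_{s\in\FF_q}\psi(sQ(w))$ and separating the term $s=0$, we get
\[
\widehat{\One_{V_0}}(\xi)=q^3\One_{\{0\}}(\xi)-q\sum_{s\ne0}\psi\big(Q(\xi)/s\big)
=q^3\One_{\{0\}}(\xi)-q\big(q\One_{V_0}(\xi)-1\big).
\]
Identity~\eqref{eq:key} follows from $\sum_{w\in V_0}\widehat g(w)=\sum_w g(w)\widehat{\One_{V_0}}(w)$.
\end{proof}

\subsection{Parameters}

We can now verify the parameters claimed in Section~2.

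\propparams*

\begin{proof}
Write $H=H_q$, and let $J$ be the all-ones matrix. Evaluating Lemma~\ref{lem:cone} at $0$ gives $N$. Evaluating it at a point of $V$ shows that every row of $H$ sums to $-q^2+q-1$. The adjacency matrices of $G_q$ and $\overline{G_q}$ are $(J+H)/2-I$ and $(J-H)/2$, so both graphs are regular of degree $(1/2+o(1))N$.

\emph{Eigenvalues.} Since $(H^2)_{uv}=\widehat{\One_{V_0}}(u+v)-1$, we have
\[
H^2=q^3I-q^2\Lambda+(q-1)J,\qquad\text{where }\Lambda_{uv}=\One_{V_0}(u+v).
\]
We claim that $\Lambda_{uv}=1$ exactly when $u$ and $v$ are proportional. One direction is clear. For the other, if $u,v,u+v\in V_0$, then $B(u,v)=0$, so $Q$ vanishes on the span of $u$ and $v$. Suppose this span is a plane. It meets the hyperplane $a=0$ in a nonzero vector, which must have $z=0$. So the plane contains $(0,0,1)$, and likewise $(1,0,0)$. But $Q(1,0,1)=1$, a contradiction.

Thus $\Lambda$ is block diagonal with all-ones blocks, and it is positive semidefinite. It follows that $H$ has norm at most $q^{3/2}$ on the orthogonal complement of the all-ones vector. This gives the eigenvalue bound.

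\emph{Degree 2.} Let $\Gamma$ be a $D$-regular graph on $N$ vertices whose least eigenvalue is at least $-\lambda<0$. By~\cite[Theorems 6 and 9]{Lov79},
\[
\vartheta(\overline\Gamma)\ge1+\frac D\lambda,\qquad \vartheta(\Gamma)\le\frac{N\lambda}{D+\lambda}.
\]
For $\Gamma=G_q$ and for $\Gamma=\overline{G_q}$, with $\lambda=q^{3/2}/2+1$, both right sides are $(1+o(1))\sqrt N$.

\emph{Cliques.} The form $\Tr B$ is a nondegenerate alternating form on $W$ over $\FF_2$. The $\FF_2$-span of a clique is totally isotropic, so it lies in a subspace $U$ with $U=U^\perp$ and $|U|=q^2$. Conversely, $U\cap V$ is a clique for every such $U$. We have $\widehat{\One_U}=q^2\One_U$, so~\eqref{eq:key} with $g=\One_U$ reads $2q^2|U\cap V_0|=2q^3$. Hence $|U\cap V|=q-1$.
\end{proof}

\section{Certifying Discrepancy}

\subsection{Upper Bound}

Recall the statement to be proved.

\thmdisc*

\subsubsection{Proof overview}

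Let $(x_v)_{v\in V}$ be Boolean variables, and regard $x$ as a function on $W$ that vanishes outside $V$. Put $K=\sum_{v\in V}x_v$. The linear form $\widehat x(v)$ is the entry $(H_qx)_v$, and it measures the bias of the vertex $v$ towards the set $x$. Let $r_s$ be the $s$-fold convolution of $x$ with itself:
\[
r_s(w)=\sum_{v_1+\cdots+v_s=w}x_{v_1}\cdots x_{v_s}.
\]
We track three families of polynomials:
\[
E_s=r_s(0),\qquad M_j=\sum_{v\in V}\widehat x(v)^{2j},\qquad T_j=\sum_{v\in V}r_{2j-1}(v)^2 .
\]
Here $E_s$ counts additive relations and $M_j$ is a moment of the biases. The quantity $T_j$ measures how often sums of $2j-1$ elements land back on the cone. By~\eqref{eq:fourier} and the definitions,
\begin{equation}\label{eq:basic}
\widehat{r_s}=\widehat x^{\,s},\quad
E_s=q^{-4}\sum_\xi\widehat x(\xi)^s,\quad
\sum_wr_s(w)=K^s,\quad
\sum_wr_s(w)^2=E_{2s},\quad
E_{2j}=\sum_{v\in V}x_vr_{2j-1}(v).
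\end{equation}

For a set of size $k$, let $c_j=E_{2j}/k^{2j}$ be the collision probability of a sum of $j$ random elements. Step (I) will show that
\[
c_{j+1}^2\le\frac{3q}{k}\,c_j^2+\frac1{q^3k}.
\]
When $k\gg q$, each round shrinks $c_j$ by a power of $k/q$, until it reaches about $(q^3k)^{-1/2}$. Step (II) will show that $M_j/k^{2j}\le q^3c_j+q$. After enough rounds this is $O(q)$, so only $O(q)$ vertices are noticeably biased.

To keep track of degrees we use the following notation.

\begin{definition}
For polynomials $f,g$, write $f\preceq_d g$ \emph{on} $\Omega$ if $g-f$ agrees on $\Omega$ with a sum of squares of polynomials of degree at most $d$. When $\Omega$ is not mentioned, it is the whole Boolean cube.
\end{definition}

This relation is transitive. It is preserved by adding inequalities, by scaling with nonnegative constants, by increasing $d$, and by shrinking $\Omega$. We also use the following rules.

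\begin{fact}\label{fact:rules}
\leavevmode
\begin{itemize}
\item[(a)] If $0\preceq_df$ and $0\preceq_eg$, then $0\preceq_{d+e}fg$.
\item[(b)] If $f$ has nonnegative coefficients and degree at most $t$, then $0\preceq_tf$. Also $0\preceq_11-x_v$ and $0\preceq_1K\pm\widehat x(\xi)$.
\item[(c)] For every integer $t\ge0$, we have $0\preceq_{\lceil t/2\rceil}K^t$.
\item[(d)] Let $p$ be a univariate polynomial. If $p\ge0$ on $\RR$ and $\deg p\le2t$, then $0\preceq_tp(f)$ for every linear form $f$. If $p\ge0$ on $[0,\infty)$ and $\deg p=2t+1$, then $0\preceq_{t+1}p(K)$.
\item[(e)] If $f\preceq_dg$ on $\Omega$ and $f,g$ have degree at most $2d$, then $\pE[f]\le\pE[g]$ for every degree-$2d$ pseudo-expectation on $\Omega$.
\end{itemize}
\end{fact}

\begin{proof}
Parts (a) and (e) follow from the definitions. For (b), every monomial equals its own square on the cube, as does $1-x_v$, and $K\pm\widehat x(\xi)$ has coefficients in $\{0,2\}$. Part (c) follows from (a) and $0\preceq_1K$.

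Part (d) uses two classical representations; see, e.g.,~\cite{PR00}. A polynomial of degree at most $2t$ that is nonnegative on $\RR$ is a sum of squares of polynomials of degree at most $t$. A polynomial of degree $2t+1$ that is nonnegative on $[0,\infty)$ equals $\sigma_0(z)+z\sigma_1(z)$, where $\sigma_0$ and $\sigma_1$ are sums of squares of polynomials of degree at most $t$.
\end{proof}

\subsubsection{Bounding the additive relations}

We first certify that taking longer sums does not increase the probability of landing at zero.

\begin{lemma}\label{lem:monotone}
For even integers $s,t\ge2$,
\[
E_{s+t}\preceq_{(s+t)/2+1}K^tE_s
\qquad\text{and}\qquad
E_{s+1}^2\preceq_{s+2}K^2E_s^2 .
\]
\end{lemma}

\begin{proof}
Fix $\xi$ and write $\alpha=\widehat x(\xi)$. Then
\[
\alpha^s(K^t-\alpha^t)=(K-\alpha)(K+\alpha)\sum_{i=0}^{t/2-1}\big(K^i\alpha^{(s+t)/2-1-i}\big)^2 .
\]
By Fact~\ref{fact:rules}(a,b), this is $\succeq_{(s+t)/2+1}0$. Summing over $\xi$ and using~\eqref{eq:basic} proves the first claim.

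Similarly, $KE_s\pm E_{s+1}=q^{-4}\sum_\xi\widehat x(\xi)^s\big(K\pm\widehat x(\xi)\big)\succeq_{s/2+1}0$ for both signs. The product of these two inequalities is the second claim.
\end{proof}

The next lemma is step (I). We would like to apply~\eqref{eq:key} to an odd convolution power squared, but its Fourier transform need not be nonnegative. Adding the square of the preceding even power repairs this.

\begin{lemma}\label{lem:step}
For every $j\ge1$,
\[
T_{j+1}\preceq_{2j+2}3qK^2E_{2j}^2+q^{-3}K^{4j+2}.
\]
\end{lemma}

\begin{proof}
Put $s=2j$, and define
\[
g(w)=r_{s+1}(w)^2+K^2r_s(w)^2 .
\]
Each $g(w)$ is a sum of squares of polynomials of degree $s+1$, so $T_{j+1}\preceq_{s+1}\sum_{w\in V_0}g(w)$.

We claim that $\widehat g(\xi)\succeq_{s+2}0$ for every $\xi$. By~\eqref{eq:fourier} and~\eqref{eq:basic},
\[
\widehat g(\xi)=q^{-4}\sum_\eta\widehat x(\eta)^s\,\widehat x(\xi+\eta)^s\,\big(K^2+\widehat x(\eta)\,\widehat x(\xi+\eta)\big).
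\]
Write $\alpha=\widehat x(\eta)$ and $\beta=\widehat x(\xi+\eta)$. Since $s$ is even, $\alpha^s\beta^s$ is the square of a polynomial of degree $s$. Moreover,
\[
K^2+\alpha\beta=\tfrac12(K+\alpha)(K+\beta)+\tfrac12(K-\alpha)(K-\beta)\succeq_20 .
\]
This proves the claim.

We may therefore drop the first sum in~\eqref{eq:key}. Dividing by $q^2$ and using~\eqref{eq:basic} gives
\[
T_{j+1}\preceq_{s+2}q\,g(0)+q^{-1}\sum_wg(w)
=q\big(E_{s+1}^2+K^2E_s^2\big)+q^{-1}\big(E_{2s+2}+K^2E_{2s}\big).
\]
Lemma~\ref{lem:monotone} provides three inequalities:
\[
E_{s+1}^2\preceq_{s+2}K^2E_s^2,\qquad
E_{2s+2}\preceq_{s+2}K^{s+2}E_s,\qquad
E_{2s}\preceq_{s+1}K^sE_s .
\]
Multiplying the last one by $K^2$ raises its index to $s+2$. Hence
\[
T_{j+1}\preceq_{s+2}2qK^2E_s^2+2q^{-1}K^{s+2}E_s .
\]
Adding the square $\big(q^{1/2}KE_s-q^{-3/2}K^{s+1}\big)^2$ to the right side completes the proof.
\end{proof}

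To iterate this bound, define univariate polynomials by
\[
\Psi_1(z)=z,\qquad\Psi_{j+1}(z)=3qz^3\,\Psi_j(z)+q^{-3}z^{4j+2}.
\]

\begin{lemma}\label{lem:iterate}
For every $j\ge1$, we have $E_{2j}^2\preceq_{2j}KT_j$ and $T_j\preceq_{2j}\Psi_j(K)$.
\end{lemma}

\begin{proof}
On the cube, $K=\sum_{v\in V}x_v^2$. So Lagrange's identity and~\eqref{eq:basic} give
\[
KT_j-E_{2j}^2=\frac12\sum_{u,v\in V}\big(x_ur_{2j-1}(v)-x_vr_{2j-1}(u)\big)^2,
\]
which is the first claim.

We prove the second by induction. For $j=1$ we have $T_1=\sum_{v\in V}x_v^2=K$ on the cube. Assume the claim for $j$. By Fact~\ref{fact:rules}(a,c),
\[
K^2E_{2j}^2\preceq_{2j+1}K^3T_j\preceq_{2j+2}K^3\Psi_j(K).
\]
Substituting this into Lemma~\ref{lem:step} yields $T_{j+1}\preceq_{2j+2}\Psi_{j+1}(K)$.
\end{proof}

The thresholds $\kappa_j$ in~\eqref{eq:kappa} were chosen to make the following estimate hold.

\begin{lemma}\label{lem:numeric}
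Let $R_j(z)=q^6z\,\Psi_j(z)$. Then $\deg R_j\le4j$, and for all $z\ge0$,
\[
R_j(z)\le\frac{\kappa_j^2}{81}\,\max\{z,\kappa_j\}^{4j}.
\]
\end{lemma}

\begin{proof}
Write $\kappa=\kappa_j$. Unrolling the recursion gives, for $z>0$,
\[
z^{-4j}R_j(z)=\frac{3^{j-1}q^{j+5}}{z^{j+1}}+\frac{q^3}{z}\sum_{i=0}^{j-2}\Big(\frac{3q}{z}\Big)^i .
\]
This shows the degree bound, and the right side is decreasing in $z$.

Evaluate it at $z=\kappa$. Since $\kappa^{j+3}=6^{j+3}q^{j+5}$, the first term is at most $\kappa^2/6^4$. Since $\kappa\ge6q$, the second term is at most $2q^3/\kappa\le\kappa^2/108$. Their sum is less than $\kappa^2/81$, which proves the bound for $z\ge\kappa$. For $z\le\kappa$, note that $R_j$ has nonnegative coefficients, so $R_j(z)\le R_j(\kappa)$.
\end{proof}

\subsubsection{Bounding the biases}

Step (II) applies~\eqref{eq:key} again, this time dropping the other sum.

\begin{lemma}\label{lem:moment}
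For every $j\ge1$, we have $M_j\preceq_{2j}q^3E_{2j}+qK^{2j}$.
\end{lemma}

\begin{proof}
Apply~\eqref{eq:key} to $g=r_{2j}$. By~\eqref{eq:basic} and $\widehat x(0)=K$,
\[
q^3E_{2j}+qK^{2j}-M_j=K^{2j}+q^2\sum_{w\in V_0}r_{2j}(w).
\]
The right side has nonnegative coefficients and degree $2j$, so Fact~\ref{fact:rules}(b) applies.
\end{proof}

\subsubsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Write $\kappa=\kappa_j$. Let $\pE$ be a degree-$4j$ pseudo-expectation in $(x,y)$ that satisfies $K=k$ and $\sum_vy_v=\ell$. Every polynomial to which we apply $\pE$ has degree at most $4j$. The constraint $K=k$ implies $\pE[p(K)]=p(k)$ for all univariate $p$ of such degree.

Let $\tau>0$. On the cube,
\[
\sum_{v\in V}\big(\tau x_v-r_{2j-1}(v)\big)^2=\tau^2K-2\tau E_{2j}+T_j .
\]
Together with Lemma~\ref{lem:iterate}, this gives $2\tau E_{2j}\preceq_{2j}\tau^2K+\Psi_j(K)$. Taking $\tau^2=\Psi_j(k)/k$, we obtain $\pE[E_{2j}]\le\sqrt{k\Psi_j(k)}$. Now use Lemmas~\ref{lem:moment} and~\ref{lem:numeric}, and the inequalities $k\ge\kappa\ge6q$:
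\begin{equation}\label{eq:Mbound}
\pE[M_j]\le\sqrt{R_j(k)}+qk^{2j}\le\Big(\frac19+\frac16\Big)\kappa k^{2j}\le\kappa k^{2j}.
\end{equation}

It remains to bring in $y$. For $t>0$, the polynomial $z^{2j}-2jt^{2j-1}z+(2j-1)t^{2j}$ is nonnegative on $\RR$, by convexity of $z^{2j}$. Substitute $z=\pm\widehat x(v)$ and multiply by $y_v$. By Fact~\ref{fact:rules}(a,b,d),
\[
\pm2jt^{2j-1}y_v\widehat x(v)
\preceq_{j+1}y_v\widehat x(v)^{2j}+(2j-1)t^{2j}y_v
\preceq_{j+1}\widehat x(v)^{2j}+(2j-1)t^{2j}y_v .
\]
We have $j+1\le2j$ and $\sum_{v\in V}y_v\widehat x(v)=x^\top H_qy$. Summing over $v\in V$ and applying $\pE$ and~\eqref{eq:Mbound} gives
\[
2jt^{2j-1}\,\big|\pE[x^\top H_qy]\big|\le\kappa k^{2j}+(2j-1)t^{2j}\ell .
\]
Choose $t=k(\kappa/\ell)^{1/(2j)}$. The right side becomes $2jt^{2j}\ell$, and so $|\pE[x^\top H_qy]|\le t\ell=k\ell(\kappa/\ell)^{1/(2j)}$.
\end{proof}

\subsection{Lower Bound}

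We turn to the limits of the certificate.

\proplower*

\begin{proof}
For the second claim, evaluate at $x=y=\One_S$, where $S$ is a clique of size $k\le q-1$.

For the first, let $A$ be the adjacency matrix of $G_q$, let $D$ be its degree, and put $\lambda=q^{3/2}/2+1$. Set $k_0=1+D/\lambda=(1-o(1))\sqrt N$. Given $1\le k\le k_0$, put $\rho=k/N$ and $\gamma=\rho(k-1)/D$. Define a linear functional by $\pE[1]=1$, $\pE[x_v]=\rho$ and $\pE[xx^\top]=\rho I+\gamma A$.

The covariance matrix $\rho I+\gamma A-\rho^2J$ annihilates the all-ones vector. On the orthogonal complement of that vector, its eigenvalues are at least $\rho-\gamma\lambda\ge0$. So $\pE$ is a degree-2 pseudo-expectation on the cube. It satisfies $K=k$, because $\rho N=k$ and $\rho+\gamma D=\rho k$.

Extend $\pE$ to polynomials in $(x,y)$ by substituting $y=x$. We have $\pE[x_ux_v]=0$ whenever $h(u,v)=-1$, and therefore $\pE[x^\top H_qy]=\pE[K^2]=k^2$.
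\end{proof}

\section{Certifying Cliques and Independent Sets}

The remaining theorem has no constraint fixing $K$, so we derive a polynomial inequality in $K$ instead.

\thmclique*

Each vertex of a clique or independent set is fully biased towards that set, which forces $M_j$ to be large. The same observation underlies Kelner's objection to the Feige--Krauthgamer pseudo-moments; see~\cite{KY23}.

\begin{proof}
Write $\kappa=\kappa_j$. Let $\Omega$ be the set of indicator vectors of cliques of $G_q$, or the set of indicator vectors of independent sets. All inequalities below are on $\Omega$.

If $x_v=1$, then $\widehat x(v)=K$ in the first case and $\widehat x(v)=2-K$ in the second. So $\sum_{v\in V}x_v\widehat x(v)^{2j}$ equals $K^{2j+1}$ or $K(K-2)^{2j}$, respectively. By convexity, $(z-2)^{2j}\ge z^{2j}-4jz^{2j-1}$ for all real $z$. In both cases, Fact~\ref{fact:rules} and Lemma~\ref{lem:moment} now give
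\[
K^{2j}(K-4j)\preceq_{j+1}\sum_{v\in V}x_v\widehat x(v)^{2j}\preceq_{j+1}M_j\preceq_{2j}q^3E_{2j}+qK^{2j}.
\]
Subtract $qK^{2j}$ and multiply by the square $K^{2j}$. Then use $(\kappa K^{2j}-q^3E_{2j})^2\succeq_{2j}0$, followed by Lemma~\ref{lem:iterate}:
\begin{align*}
K^{4j}(K-4j-q)&\preceq_{3j}q^3K^{2j}E_{2j}\\
&\preceq_{2j}\frac\kappa2K^{4j}+\frac{q^6}{2\kappa}E_{2j}^2\\
&\preceq_{2j+1}\frac\kappa2K^{4j}+\frac{R_j(K)}{2\kappa}.
\end{align*}
Since $2j+1\le3j$, we have shown that $p(K)\preceq_{3j}0$, where
\[
p(z)=z^{4j}\Big(z-4j-q-\frac\kappa2\Big)-\frac{R_j(z)}{2\kappa}.
\]
This polynomial has degree exactly $4j+1$.

By assumption, $4j+q\le2q\le\kappa/3$. Using Lemma~\ref{lem:numeric} and $\frac13+\frac12+\frac1{162}<1$, we get
\[
p(z)\ge z^{4j+1}-\kappa\max\{z,\kappa\}^{4j}\qquad\text{for all }z\ge0 .
\]
For $z\ge\kappa$ the right side is at least $\kappa^{4j}(z-\kappa)$. For $0\le z\le\kappa$ it is at least $-\kappa^{4j+1}$. Hence $p(z)\ge\kappa^{4j}(z-2\kappa)$ on all of $[0,\infty)$. By Fact~\ref{fact:rules}(d),
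\[
\kappa^{4j}(K-2\kappa)\preceq_{2j+1}p(K)\preceq_{3j}0 .
\]
Thus every degree-$6j$ pseudo-expectation on $\Omega$ has $\pE[K]\le2\kappa$.
\end{proof}

\appendix

\section{Bounding only the clique number is easy}\label{app:onesided}

This appendix explains why we asked for cliques and independent sets together. It is not used in the proofs above, and we make no claim of novelty for it.

Let $\langle\cdot,\cdot\rangle$ be a nondegenerate alternating form on $\FF_2^{2r}$. Let $\Gamma$ be the strongly regular graph on the $N=4^r-1$ nonzero vectors in which $u$ and $v$ are adjacent when $\langle u,v\rangle=1$. A maximal isotropic subspace gives an independent set of size $2^r-1\approx\sqrt N$. So $\Gamma$ solves neither of our two problems below the square root. Its clique number alone, however, has a much better certificate.

\begin{proposition}
We have $\SOS_6(\Gamma)\le52(N+1)^{1/3}$.
\end{proposition}

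\begin{proof}
Put $\mu=(N+1)^{1/3}$ and $\widehat x(\xi)=\sum_vx_v(-1)^{\langle v,\xi\rangle}$. Four distinct vertices of a clique cannot sum to zero, since their sum has product $1$ with each of them. Hence, on the set of cliques,
\[
K(K-2)^4=\sum_vx_v\widehat x(v)^4\preceq_3\sum_{\xi\in\FF_2^{2r}}\widehat x(\xi)^4=\mu^3(3K^2-2K)\preceq_13\mu^3K^2 .
\]
Let $p(z)=z(z-2)^4-3\mu^3z^2$. For $z\ge4\mu$ we have $p(z)\ge z^5/64\ge\mu^4z$. For $0\le z\le4\mu$ we have $p(z)\ge-48\mu^5$. So $p(z)\ge\mu^4(z-52\mu)$ on $[0,\infty)$, and Fact~\ref{fact:rules}(d,e) finishes the proof.
\end{proof}

\end{document}
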